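\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\e}{\epsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\title{Hausdorff Convergence to the Wulff Crystal in Supercritical Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A percolation cluster on $\Z^d$, $d\ge3$, conditioned to be large and finite, is shown to converge to the Wulff crystal in the Hausdorff distance for every $p\in(p_c,1)$. Filaments on both sides of the crystal are excluded, with a probability bound of the optimal exponential order.
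\end{abstract}

\maketitle

\section{Introduction}
Wulff's principle predicts that a droplet of one phase inside another takes the shape that minimizes an anisotropic surface energy. Deriving this prediction from a microscopic model is a basic problem of statistical mechanics. Its simplest instance asks what a supercritical percolation cluster looks like when it is conditioned to be large and finite.

In the plane this was answered by Alexander, Chayes and Chayes \cite{ACC}, who showed that the boundary of the cluster is uniformly close to that of the Wulff shape. Uniform results for the planar Ising model were obtained in \cite{DKS,IS}. In higher dimensions, the Wulff construction was carried out by Cerf \cite{Cerf00,Cerf06} for percolation, and by Bodineau \cite{Bod} and Cerf and Pisztora \cite{CP} for the Ising model; see the survey \cite{BIV}, and \cite{Gold} for a related isoperimetric problem.

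The theorems in dimension $d\geq 3$ identify the shape only in an $L^1$ or weak sense. The reason is that they rest on large deviation principles of surface order. For a droplet of linear size $N$, these detect probabilities of order $e^{-cN^{d-1}}$, while a filament of length $N$ costs only $e^{-CN}$. Such estimates thus leave room for filaments of length $o(N^{d-1})$. Bodineau and Ioffe \cite{BI} proved Hausdorff stability for flat Ising interfaces, with no volume constraint and under a strict convexity assumption on the surface tension. To our knowledge, it has remained open whether the percolation droplet converges in the Hausdorff distance when $d\ge 3$, and even whether its diameter is $O(N)$.

We settle both questions throughout the supercritical phase. Our approach comes from the calculus of variations: it is a probabilistic version of the argument by which De Rosa and Neumayer \cite{DRN} bound the diameter of local minimizers of anisotropic surface energies.

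Consider Bernoulli bond percolation on $\Z^d$, $d\geq3$, with parameter $p\in(p_c,1)$. Let $\C$ be the open cluster of the origin, let $\C_\infty$ be the set of vertices lying in infinite clusters, and let $\theta=\PP(0\in\C_\infty)$. For a positive integer $n$ we set
\[
N=n^{1/d},\qquad A_n=\{n\le|\C|<\infty\},\qquad q(n)=\PP(A_n),\qquad \PP_n=\PP(\,\cdot\mid A_n).
\]
Let $W\subset\R^d$ be the Wulff crystal of the model, normalized to have volume $1/\theta$. It is a convex body, symmetric about the origin; see Section~\ref{ssec: known}.

\begin{theorem}\label{thm: main}
Let $d\ge3$ and $p\in(p_c,1)$. There are constants $c,C>0$, depending only on $d$ and $p$, with the following property. Given $\e\in(0,1)$, let $G_\e$ be the event that for some $x\in\Z^d$,
\begin{equation}\label{eqn: main}
\C\subset x+(1+\e)NW,\qquad \C_\infty\cap\big(x+(1-\e)NW\big)=\emptyset,\qquad \sup_{y\in x+NW}\dist(y,\C)\le \e N .
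\end{equation}
Then for all $n\ge n_0(d,p,\e)$,
\[
e^{-C\e N}\le \PP_n(G_\e^c)\le e^{-c\e N}.
\]
\end{theorem}

\begin{remark}
The first and third conditions in \eqref{eqn: main} give $\inf_x d_H(N^{-1}\C,x+W)\to0$ in $\PP_n$-probability, where $d_H$ is the Hausdorff distance. In particular $N^{-1}\diam\C\to\diam W$. The second condition says that the infinite cluster sends no filament into the crystal. Thus the interface between the two phases lies in a shell of width $o(N)$.
\end{remark}

\begin{remark}
Deviations in the Hausdorff distance have linear order in every dimension, whereas deviations in $L^1$ have surface order. The lower bound comes from attaching one straight filament.
\end{remark}

\begin{remark}
We use no smoothness or strict convexity of $W$, so facets are allowed. We do use the independence of the edges, and we do not treat the Ising model or other random cluster models.
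\end{remark}

We now outline the proof. The diameter bound of \cite{DRN} has three ingredients: (1) a concavity argument, which turns a perimeter bound into the concentration of volume on a few pieces; (2) a way to restore lost volume at a cost proportional to the loss; and (3) a truncation argument, which leads to a differential inequality for the volume far from the main pieces. The feature that matters here is that the energy is never compared with the optimal value. The set is compared only with modifications of itself. This suits our problem, because the asymptotics of $\log q(n)$ are known only up to an error $o(N^{d-1})$, which is far larger than the cost of a filament.

For ingredient (3), we cut the cluster along a shell around the crystal that it crosses in few points. Choosing a thin section in this way is also central to \cite{BI}. Removing an outer part of volume $m$ gains a factor $\exp(-cm^{(d-1)/d})$, but it destroys the constraint $|\C|\ge n$. So everything depends on the ratio $q(n-m)/q(n)$. The classical supermultiplicative inequality of Kunz and Souillard \cite{KS} bounds this ratio by roughly $\exp(Cm^{(d-1)/d})$, which cancels the gain.

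Ingredient (2) is therefore the heart of the matter. Its continuum version goes back to Almgren \cite{Alm}, and in \cite{DRN} it is achieved by a dilation, which has no analogue on the lattice. In Section~\ref{sec: volume} we instead open the configuration along a hyperplane and insert a fresh layer. This adds volume at a cost of $C/N$ per vertex, but only in portions larger than $N^{d-1}$. To pass to smaller portions, we show that $-\log q$ is semiconcave, using the fluctuations of the number of leaves of the cluster. That device is related to the use of patterns in ratio limit theorems \cite{Kes,Mad,HK}.

Ingredient (1) enters twice. It provides a hyperplane along which the droplet has a large section with small boundary. It also shows that, although the cut may shatter the inner part of the cluster, few of the fragments need to be reattached. The diameter bound is proved in Section~\ref{sec: diameter}. In Section~\ref{sec: uniform} we exclude inward filaments and combine these results with Cerf's theorem.

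\section{Preliminaries}
We collect here our conventions, the results we quote, and three estimates for finite clusters.

\subsection{Basic notation}
Distances and diameters are taken in the sup norm, and $|\cdot|$ denotes cardinality. We write $\partial D$ for the edge boundary of a set of vertices $D$. A set is \emph{$*$-connected} if it is connected when points at distance $1$ are declared adjacent. For $V\subset\Z^d$, a \emph{$V$-cluster} is an open cluster of the subgraph induced on $V$. For $S\subset\Z^d$, we let $\C(S)$ be the union of the open clusters meeting $S$. We put
\[
\alpha=\frac{d-1}{d},\qquad \Lambda_n=[-n^2,n^2]^d\cap\Z^d,
\]
so that $n^\alpha=N^{d-1}$. The letters $c,C$ denote positive constants depending only on $d$ and $p$, and $n$ is always assumed to be large.

The concavity lemma of \cite[Lemma 4.1]{DRN} will be used in the following form. If $\beta\in(0,1)$, $a_i\ge0$ and $\sum_i a_i^\beta\le\kappa$, then for every $\tau>0$,
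\begin{equation}\label{eqn: concavity}
|\{i:a_i\ge\tau\}|\le\kappa\tau^{-\beta}\qquad\text{and}\qquad \sum_{a_i<\tau}a_i\le\kappa\tau^{1-\beta}.
\end{equation}

\subsection{Classical results on supercritical percolation}\label{ssec: known}
By \cite{ADS} (see \cite[Theorem 8.61]{Gri}),
\begin{equation}\label{eqn: lower}
q(n)\ge \exp(-CN^{d-1}).
\end{equation}
Writing $\pi(k)=\PP(|\C|=k)$, the inequality of \cite{KS} (see \cite[Lemma 6.102]{Gri}) reads
\begin{equation}\label{eqn: KS}
\frac{\pi(k)}{k}\,\frac{\pi(l)}{l}\le \frac{(1-p)^2}{p}\,\frac{\pi(k+l)}{k+l}.
\end{equation}
Thick slabs percolate \cite{GM}. Hence there are $h_0$ and $\theta_*>0$ such that for $h\ge h_0$, every vertex of $\{1,\dots,h\}\times\Z^{d-1}$ lies in an infinite cluster of this slab with probability at least $\theta_*$.

An \emph{$L$-cube} is a translate of $\{0,\dots,L-1\}^d$. We call an $L$-cube $Q$ \emph{good} if every $\lceil L/10\rceil$-cube in $Q$ contains an open path of diameter at least $L/20$, and all open paths in $Q$ of diameter at least $L/20$ lie in a single $Q$-cluster. This cluster is the \emph{main cluster} of $Q$. By \cite{Pis} together with \cite{GM} (see also \cite{AP,PP}), for large $L$ we have
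\begin{equation}\label{eqn: good}
\PP(Q\text{ is not good})\le e^{-cL}.
\end{equation}

Finally, we recall the Wulff theorem in its weak form. It will be used only in Section~\ref{ssec: conclusion}.

\begin{theorem}[Cerf \cite{Cerf00,Cerf06}]\label{thm: cerf}
There is a convex body $W=-W$ of volume $1/\theta$ such that for every $\gamma>0$ there is $c_\gamma>0$ with the following property. If $N$ is a large integer and $n=N^d$, then with $\PP_n$-probability at least $1-\exp(-c_\gamma N^{d-1})$ there is $x\in\Z^d$ such that
\begin{equation}\label{eqn: weak}
\bigg|\frac1n\sum_{y\in\C}g\Big(\frac{y-x}{N}\Big)-\theta\int_Wg\,\bigg|\le\gamma\qquad\text{for all $1$-Lipschitz }g:\R^d\to[-1,1].
\end{equation}
\end{theorem}

\subsection{Coarse graining}\label{ssec: coarse}
The arguments in this subsection are Peierls estimates in the style of \cite{KZ,Pis}. A vertex $y\in2\Z^d$ is \emph{pendant} if all edges at $y$ other than $\{y,y+e_1\}$ are closed. For an even integer $K$ and a \emph{site} $i\in\Z^d$, consider the blocks
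\[
B_i=Ki+\{0,\dots,K-1\}^d,\qquad B_i^+=Ki+\{-K,\dots,2K-1\}^d.
\]
The site $i$ is \emph{white} if $B_i^+$ is good and $B_i$ contains a pendant vertex $y$ such that $y+e_1$ is in the main cluster of $B_i^+$. Otherwise it is \emph{black}.

By percolation in slabs, a given $y\in2\Z^d$ is pendant with $y+e_1\in\C_\infty$ with positive probability. So ergodicity and \eqref{eqn: good} show that a site is white with probability tending to $1$ as $K\to\infty$. The colors of sites at mutual distance at least $3$ are independent. Therefore
\[
\PP(\text{all sites of $T$ are black})\le\rho^{|T|}\qquad\text{for all finite }T\subset\Z^d,
\]
where $\rho\to0$ as $K\to\infty$. There are at most $C_d^{\,j}$ $*$-connected sets of size $j$ through a given site, where $C_d$ depends only on $d$. We fix $K$ so that $\rho$ is small enough, in terms of $d$ alone, for the sums below to converge as stated.

Let $\K$ be a finite open cluster of diameter at least $3K$, and let $\mathbf K=\{i:B_i\cap\K\ne\emptyset\}$. If $i\in\mathbf K$ is white, then $\K$ contains the main cluster of $B_i^+$, so all neighbors of $i$ belong to $\mathbf K$. For a connected component $U$ of $\Z^d\setminus\mathbf K$, let $\Gamma(U)$ be the set of sites of $\mathbf K$ with a nearest neighbor in $U$. We have just seen that $\Gamma(U)$ is black, and it is $*$-connected by \cite[Lemma 2.1]{DP} or \cite{Tim}. If $U$ is finite, this gives $|\Gamma(U)|\ge\diam U$. If $U$ is the infinite component, we write $\Gamma(\K)=\Gamma(U)$. Connectedness and the Loomis--Whitney inequality then give
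\begin{equation}\label{eqn: contour}
|\Gamma(\K)|\ge\diam\mathbf K\qquad\text{and}\qquad|\Gamma(\K)|\ge c\,(|\K|^\alpha+\diam\K).
\end{equation}

When $\C(S)$ is finite, we define
\[
\Phi(S)=\sum_{\K}\big(|\K|^\alpha+\diam\K\big),
\]
where the sum runs over the distinct clusters meeting $S$. This quantity plays the role of the perimeter.

\begin{lemma}\label{lem: perimeter}
For every finite nonempty $S\subset\Z^d$ and every $g\ge0$,
\[
\PP\big(|\C(S)|<\infty,\ \Phi(S)\ge g\big)\le\exp(C|S|-cg).
\]
\end{lemma}
\begin{proof}
Let $\Gamma$ be the union of the sets $\Gamma(\K)$ over the clusters $\K$ that meet $S$ and have diameter at least $3K$. A block meets at most $K^d$ clusters, and each of the remaining clusters contributes at most $C$ to $\Phi(S)$. So \eqref{eqn: contour} gives $|\Gamma|\ge c\,\Phi(S)-C|S|$.

Each $*$-component of $\Gamma$ contains some $\Gamma(\K)$. Assign to it a point $y\in S\cap\K$; different components receive different points. If $y\in B_i$, then the last site of $\mathbf K$ on the ray $i+\mathbb N e_1$ lies in $\Gamma(\K)$, and its distance from $i$ is at most the size of the component. To specify a set $\Gamma$ of size $j$, it thus suffices to give the sizes $(j_y)_{y\in S}$ of the components, and for each $j_y>0$ a $*$-connected set of size $j_y$ through one of $j_y+1$ given sites. There are at most $2^{|S|+j}(2C_d)^j$ possibilities, and each is black with probability at most $\rho^j$. Summing over $j\ge cg-C|S|$ proves the lemma.
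\end{proof}

\begin{lemma}\label{lem: black}
Let $\mathbf B$ be the union of the $*$-components of black sites that meet $\Lambda_n$ and have at least $(\log n)^2$ sites. Then $\PP(|\mathbf B|\ge g)\le e^{-g}$ for all $g\ge1$. Moreover, with probability at least $1-e^{-cn}$, at least half of the sites are white in every finite connected set that contains $0$ and has at least $n/K^d$ sites.
\end{lemma}
\begin{proof}
Black components are almost surely finite. If $|\mathbf B|=j$, then $\mathbf B$ has at most $j/(\log n)^2$ components. So there are at most $2^j|\Lambda_n|^{j/(\log n)^2}C_d^{\,j}\le(4C_d)^j$ possible values of $\mathbf B$ of size $j$. This gives the first claim. The second follows by summing $C_d^{\,j}2^j\rho^{j/2}$ over $j\ge n/K^d$.
\end{proof}

\subsection{Joining finite clusters}
Our constructions will produce several finite clusters where a single one is needed. The next lemma merges them at a polynomial cost per cluster.

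\begin{lemma}\label{lem: join}
Let $F(s,k)$ be the event that there are at most $s$ finite clusters, each meeting $\Lambda_n$, with at least $k$ vertices in total. If $s\ge1$ and $1\le k\le2n$, then $\PP(F(s,k))\le n^{Cs}q(k)$.
\end{lemma}
\begin{proof}
There are at most $n^{Cs}$ ways to choose one vertex of $\Lambda_n$ in each cluster. By Lemma~\ref{lem: perimeter} and \eqref{eqn: lower}, families with more than $n^2$ vertices therefore contribute at most $n^{Cs}\exp(-cn^{2\alpha})\le n^{Cs}q(k)$.

Consider a family with at most $n^2$ vertices. As long as two of its clusters are joined by a closed edge, open that edge. This changes fewer than $s$ edges, all in $[-2n^2,2n^2]^d$. At the price of a factor $n^{Cs}$, we may thus assume that no edge joins two clusters of the family. The events that prescribe such clusters depend on disjoint sets of edges. Hence the probability that given vertices lie in clusters of this kind, of sizes $k_1,\dots,k_j$, is at most $\prod_i\pi(k_i)$. By \eqref{eqn: KS} this is at most $n^{Cs}\pi(k_1+\dots+k_j)$. It remains to sum over $j\le s$, the vertices, and the sizes.
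\end{proof}

\section{Matching the volume constraint}\label{sec: volume}
Our goal in this section is to bound the cost of adding volume to a large finite cluster. Set
\[
\ell=\lceil(\log n)^3\rceil\qquad\text{and}\qquad h=\ell^{3d}.
\]

\begin{theorem}\label{thm: volume}
For all large $n$ and all integers $0\le m\le n/2$,
\begin{equation}\label{eqn: volume}
\log\frac{q(n-m)}{q(n)}\le\frac CN\min\big\{hm,\ m+hN^{d-1}\big\}.
\end{equation}
In particular, for every $\eta>0$ there is $\delta>0$ such that, for all large $n$,
\begin{equation}\label{eqn: cheap}
q(n-m)\le \exp(\eta m^\alpha)\,q(n)\qquad\text{whenever }0\le m\le\delta n.
\end{equation}
\end{theorem}

The second bound in \eqref{eqn: volume} comes from Lemma~\ref{lem: layer}. The first follows by combining it with Lemma~\ref{lem: semiconcave}.

\subsection{Inserting a layer}
Between two pieces of a single phase, a fresh layer can be inserted almost for free. We pay only along the curve, or in general the codimension two set, where the hyperplane meets the interface.

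\begin{lemma}\label{lem: layer}
There is $a=a(d,p)>0$ such that for all large $n$,
\[
q\big(n+\lceil ahN^{d-1}\rceil\big)\ge\exp(-ChN^{d-2})\,q(n).
\]
\end{lemma}
\begin{proof}
{\it Step 1: A coarse droplet with bounded perimeter.}
By \eqref{eqn: good}, the probability that $\Lambda_n$ contains $j$ disjoint $\ell$-cubes that are not good is at most $(|\Lambda_n|e^{-c\ell})^j\le e^{-j}$. Let $E$ be the event that $n\le|\C|\le n^2/4$, that $|\mathbf B|\le MN^{d-1}$, and that $\Lambda_n$ contains at most $MN^{d-1}$ disjoint $\ell$-cubes that are not good. By Lemmas~\ref{lem: perimeter} and~\ref{lem: black} and by \eqref{eqn: lower}, we can fix $M=M(d,p)$ so that $\PP(E)\ge q(n)/2$.

Take a configuration $\omega\in E$. Let $\mathbf D$ consist of the sites whose blocks meet $\C$, together with all components of the complement of this set that have diameter less than $(\log n)^2$. Let $D=\bigcup_{i\in\mathbf D}B_i$. By Section~\ref{ssec: coarse}, every site of $\mathbf D$ with a nearest neighbor outside $\mathbf D$ belongs to $\mathbf B$. Hence
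\begin{equation}\label{eqn: D}
\C\subset D,\qquad|\partial D|\le CN^{d-1},\qquad\dist(y,\C)\le\ell/10\quad\text{for all }y\in D.
\end{equation}
Call a vertex \emph{irregular} if it is within distance $3\ell$ of an endpoint of an edge of $\partial D$, or of an $\ell$-cube in $\Lambda_n$ that is not good. There are at most $C\ell^dN^{d-1}$ irregular vertices.

\smallskip
{\it Step 2: Choice of the hyperplane.}
Write vertices as $(t,z)\in\Z\times\Z^{d-1}$, and let $D_t=\{z:(t,z)\in D\}$. The isoperimetric inequality in $\Z^{d-1}$ gives
\[
\sum_t|D_t|^{\frac{d-2}{d-1}}\le C\sum_t|\partial D_t|\le C|\partial D|\le CN^{d-1}.
\]
By \eqref{eqn: concavity}, there is $a_0>0$ such that the slices with $|D_t|<a_0N^{d-1}$ contain at most $n/2$ vertices in total. Every slice satisfies $|D_t|\le|\partial D|\le CN^{d-1}$, and $|D|\ge n$. So at least $cN$ slices have $|D_t|\ge a_0N^{d-1}$. By averaging over these, we find $t$ with $|t|\le n^2$ such that
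\begin{equation}\label{eqn: slice}
|D_t|\ge a_0N^{d-1},\qquad|\partial D_t|\le CN^{d-2},\qquad|R|\le C\ell^dN^{d-2},
\end{equation}
where $R=\{z:(t,z)\text{ is irregular}\}$. From now on we fix a deterministic $t$ for which the event $E_t$, that $E$ and \eqref{eqn: slice} hold, has probability at least $q(n)/(5n^2)$. On $E_t$ we have two facts.
\begin{enumerate}
\item[(a)] If $z\notin D_t\cup R$, then neither $(t,z)$ nor $(t+1,z)$ belongs to $D$.
\item[(b)] If $z\in D_t\setminus R$, then all vertices within distance $3\ell$ of $(t,z)$ belong to $D$. Moreover, the open clusters of $(t,z)$ and $(t+1,z)$ either equal $\C$ or have diameter less than $\ell$.
\end{enumerate}
Only the last assertion needs comment. An $\ell$-cube centered within distance $1$ of $(t,z)$ is good. By \eqref{eqn: D}, $\C$ contains its main cluster, and so does any cluster of diameter at least $\ell$ through $(t,z)$ or $(t+1,z)$.

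\smallskip
{\it Step 3: The hyperplane cuts $\C$ into few large pieces.}
Let $H_-=\{x_1\le t\}$ and $H_+=\{x_1\ge t+1\}$. We call the $H_\pm$-clusters \emph{half-clusters}, and we call them \emph{large} if their diameter is at least $\ell$. We claim that on $E_t$,
\begin{equation}\label{eqn: pieces}
\C\text{ contains at most $C\ell^{2d}N^{d-2}$ large half-clusters, and these cover all but $C\ell N^{d-1}$ vertices of $\C$.}
\end{equation}
This is clear if $\C$ is a single half-cluster. Otherwise every half-cluster in $\C$ meets $\{t,t+1\}\times\Z^{d-1}$. Those that are not large lie in $D\cap\{|x_1-t|\le\ell\}$, which has at most $C\ell N^{d-1}$ vertices.

Now let $\K\subset\C$ be a large half-cluster, say in $H_-$, and let $(t,z)\in\K$. If $z\notin R$, then $z\in D_t$ by (a). Let $Q(z)\subset H_-$ be an $\ell$-cube with one face in $\{x_1=t\}$, centered within distance $1$ of $(t,z)$. This cube is good, and $\K$ contains its main cluster. Move $z$, together with its cube, by unit steps in a fixed coordinate direction. The point reaches $R$ before it leaves $D_t$. Until then the cubes are good, and consecutive cubes share a $\lceil\ell/10\rceil$-cube, so $\K$ contains all of their main clusters. In every case, $\K$ has a vertex within distance $2\ell$ of $\{t\}\times R$. The same argument applies in $H_+$. The number of large half-clusters in $\C$ is thus at most $C\ell^d|R|$, which proves \eqref{eqn: pieces}.

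\smallskip
{\it Step 4: Insertion.}
Let $\tilde\omega$ be an independent percolation configuration. Define $\omega'$ to be equal to $\omega$ on the edges inside $H_-$, to the translate of $\omega$ by $he_1$ on the edges inside $H_++he_1$, and to $\tilde\omega$ on all other edges. Since $t$ is deterministic, $\omega'$ has law $\PP$.

Given $\omega\in E_t$, let $T=\{t+1,\dots,t+h\}\times D_t$. A \emph{column} is a set $\{t+1,\dots,t+h\}\times\{z\}$, where $z\in D_t$ is an endpoint of an edge of $\partial D_t$. Consider the following requirements on $\tilde\omega$.
\begin{enumerate}
\item[(i)] The edges that leave $T$ in the directions $\pm e_2,\dots,\pm e_d$ are closed.
\item[(ii)] For $z\in R$, the edges $\{(t,z),(t+1,z)\}$ and $\{(t+h,z),(t+h+1,z)\}$ are closed.
\item[(iii)] The edges inside each column are open.
\item[(iv)] At least $\theta_*|T|/2$ vertices of $T$ are connected inside $T$ to a column.
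\end{enumerate}
A vertex of $T$ in an infinite cluster of the inserted slab is connected inside $T$ to a column. The expected number of vertices counted in (iv) is therefore at least $\theta_*|T|$, and (iv) has probability at least $\theta_*/2$. Events (iii) and (iv) are increasing and depend on edges inside $T$, while (i) and (ii) concern other edges. By the Harris inequality and \eqref{eqn: slice}, all four hold with conditional probability at least $\exp(-ChN^{d-2})$.

Assume that they hold. Let $X$ be the union of $T$, the half-clusters in $\C$, and the half-clusters through $(t,z)$ and $(t+1,z)$ for $z\in D_t\setminus R$, where those in $H_+$ are translated by $he_1$. By (b), $X$ is finite. We check that no open edge of $\omega'$ leaves $X$. By (i), it suffices to examine the two edges in (ii) for each $z\in\Z^{d-1}$. If $z\in R$, they are closed. If $z\in D_t\setminus R$, all their endpoints are in $X$. If $z\notin D_t\cup R$, none of their endpoints is in $X$: by (b) and \eqref{eqn: D}, all the half-clusters in question were contained in $D$, so (a) applies.

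Consequently the clusters of $\omega'$ that contain a column, or a large half-cluster from $\C$, are finite. They meet $\Lambda_n$. By \eqref{eqn: slice} and \eqref{eqn: pieces}, their number is at most some $s\le C\ell^{2d}N^{d-2}$, and their total size is at least
\[
n-C\ell N^{d-1}+\tfrac12\theta_*a_0hN^{d-1}\ge k:=n+\lceil ahN^{d-1}\rceil,\qquad a=\tfrac14\theta_*a_0.
\]
Lemma~\ref{lem: join} now gives
\[
\frac{q(n)}{5n^2}\exp(-ChN^{d-2})\le\PP(F(s,k))\le n^{Cs}q(k).
\]
Since $s\log n\le hN^{d-2}$ for large $n$, the lemma follows.
\end{proof}

\subsection{A semiconcavity estimate}
The size of $\C$ contains a binomial term with variance of order $n$. This rules out abrupt increases in the slope of $-\log q$.

\begin{lemma}\label{lem: semiconcave}
For all large $n$, we have $q(n)^2\le(1+C/n)\,q(n-1)\,q(n+1)$.
\end{lemma}
\begin{proof}
The set of pendant vertices does not depend on the edges $\{y,y+e_1\}$ with $y\in2\Z^d$. Condition on the states of all edges except the edges $\{y,y+e_1\}$ with $y\ne0$ pendant. These remaining edges are conditionally independent, and each is open with probability $p$. Let $\C_0$ be the cluster of the origin when they are all closed, and let $Y$ be the number of pendant vertices $y\ne0$ with $y+e_1\in\C_0$. Then $\C$ is finite exactly when $\C_0$ is. In that case $|\C|=|\C_0|+Z$, where $Z$ is conditionally binomial with parameters $Y$ and $p$.

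On $A_n$, the sites whose blocks meet $\C$ form a connected set that contains $0$ and has at least $n/K^d$ elements. Each white one provides a pendant vertex $y$ with $y+e_1\in\C$, and hence $y+e_1\in\C_0$. By Lemma~\ref{lem: black}, there is $c_0>0$ such that $\PP(A_n,\ Y<c_0n)\le e^{-cn}$.

Let $b$ be the conditional mass function of $Z$, and let $\tau=\min\{p,1-p\}/2$. If $Y\ge c_0n$, then $Z\notin[\tau Y,(1-\tau)Y]$ with conditional probability at most $e^{-cn}$. For $j$ in this interval,
\[
\frac{b(j)^2}{b(j-1)b(j+1)}=\frac{(j+1)(Y-j+1)}{j(Y-j)}\le1+\frac Cn.
\]
The Cauchy--Schwarz inequality therefore yields
\begin{align*}
q(n)&\le2e^{-cn}+\Big(1+\frac Cn\Big)^{1/2}\,\mathbb E\Big[1_{\{|\C_0|<\infty\}}\sum_{j\ge n-|\C_0|}\sqrt{b(j-1)b(j+1)}\Big]\\
&\le2e^{-cn}+\Big(1+\frac Cn\Big)^{1/2}\sqrt{q(n-1)q(n+1)}.
\end{align*}
By \eqref{eqn: lower}, the first term is at most $q(n)/n$, and it can be absorbed.
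\end{proof}

\subsection{Proof of the volume estimate}
\begin{proof}[Proof of Theorem~\ref{thm: volume}]
The function $f=-\log q$ is nondecreasing. Apply Lemma~\ref{lem: layer} with $k\in[n/4,n]$ in place of $n$. For a small constant $a'>0$ and $J=\lfloor a'hN^{d-1}\rfloor$, we obtain
\begin{equation}\label{eqn: coarse}
f(k+J)-f(k)\le CJ/N\qquad\text{for all }k\in[n/4,n].
\end{equation}
Iterating gives $f(n)-f(n-m)\le C(m+J)/N$, which is the second bound in \eqref{eqn: volume}.

Next, let $\Delta_k=f(k)-f(k-1)$, and fix $k\in[n/2,n]$. By \eqref{eqn: coarse}, there is $k'\in(k-J,k]$ with $\Delta_{k'}\le C/N$. Lemma~\ref{lem: semiconcave} gives $\Delta_{j+1}\le\Delta_j+C/n$ for $k'\le j<k$. Thus
\begin{equation}\label{eqn: fine}
\Delta_k\le\frac CN+\frac{CJ}{n}\le\frac{Ch}{N}\qquad\text{for all }k\in[n/2,n],
\end{equation}
and summing gives the first bound in \eqref{eqn: volume}.

Finally, let $m\le\delta n$. If $m\ge hN^{d-1}$, the right-hand side of \eqref{eqn: volume} is at most $Cm/N\le C\delta^{1/d}m^\alpha$. Otherwise it is at most $Ch\,m^{1/d}N^{-1}m^\alpha\le Ch^2N^{-1/d}m^\alpha$. Both are at most $\eta m^\alpha$ when $\delta$ is small and $n$ is large.
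\end{proof}

\section{The diameter bound}\label{sec: diameter}
We now show that a cluster with little volume outside a copy of the crystal is, with high probability, contained in a slightly larger copy.

\begin{theorem}\label{thm: diameter}
For every $\e\in(0,1)$ there is $\delta>0$ such that for all large $n$ and all $x\in\Z^d\cap[-n^2/2,n^2/2]^d$,
\[
\PP_n\Big(|\C\setminus(x+NW)|\le\delta n\ \text{ and }\ \C\not\subset x+(1+\e)NW\Big)\le e^{-c\e N}.
\]
The constant $c$ does not depend on $\e$.
\end{theorem}

The cost of cutting the cluster at $s$ points will be measured by the entropy
\[
\psi(s)=s\log\frac{eN^{d-1}}{s},\qquad0\le s\le N^{d-1},
\]
with $\psi(0)=0$. This function is increasing and satisfies $\psi(s)\ge s$. The proof has three parts. Lemma~\ref{lem: ode} finds a cut whose entropy is small compared with the gain. Lemma~\ref{lem: inner} rebuilds one cluster from the fragments inside the cut. Theorem~\ref{thm: volume} then restores the volume that was lost.

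\subsection{A lemma about decreasing sequences}
The following is a discrete form of the differential inequality in the proof of \cite[Theorem 4.1]{DRN}, adapted to the extra logarithm in $\psi$.

\begin{lemma}\label{lem: ode}
Given $\eta,\tau\in(0,1)$, there is $\delta>0$ such that the following holds for all large $n$. Suppose that $T\ge\tau N$ and $\delta n\ge m_0\ge m_1\ge\dots\ge m_T\ge1$. Then there is an index $0<r<T$ such that $s_r=m_{r-1}-m_{r+1}$ satisfies
\[
s_r\le N^{d-1}\qquad\text{and}\qquad\psi(s_r)\le\eta\,m_r^\alpha.
\]
\end{lemma}
\begin{proof}
Suppose that no such index exists. Put $u_r=m_r/n$ and $\xi_r=s_r/N^{d-1}$. For each $0<r<T$, either $\xi_r>1$ or $\xi_r\log(e/\xi_r)>\eta u_r^\alpha$. On $(0,1]$ we have $\xi\log(e/\xi)\le C\xi^{1-1/(2d)}$. With $\kappa=1/(2d-1)$, it follows in both cases that
\[
u_{r-1}-u_{r+1}=\frac{\xi_r}{N}\ge\frac{c_\eta}{N}\,u_r^{1-\kappa}.
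\]
The set $I_j=\{0<r<T:2^{-j-1}\delta<u_r\le2^{-j}\delta\}$ is an interval. Sum the last inequality over $I_j$ without its two endpoints. The left-hand side telescopes to at most $2^{1-j}\delta$, so
\[
|I_j|\le2+C_\eta N(2^{-j}\delta)^\kappa.
\]
Since $I_j$ is empty for $j>\log_2n$, we conclude that $T\le C\log n+C_\eta\delta^\kappa N$. This contradicts $T\ge\tau N$ when $\delta$ is small and $n$ is large.
\end{proof}

\subsection{Reassembling the inner fragments}
Applying Lemma~\ref{lem: join} to all the fragments would cost $s\log n$, which is too much when $s$ is close to $N^{d-1}$. By concavity, only a few fragments are large, and the others can be discarded.

\begin{lemma}\label{lem: inner}
Let $S\subset\Lambda_n$ have $s$ elements, where $1\le s\le N^{d-1}$, and let $3n/4\le k\le n$. Then
\[
\PP\big(k\le|\C(S)|<\infty\big)\le e^{C\psi(s)}q(k).
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem: perimeter} and \eqref{eqn: lower}, there is $M=M(d,p)$ such that
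\[
\PP\big(|\C(S)|<\infty,\ \Phi(S)\ge MN^{d-1}\big)\le q(n)\le q(k).
\]
Suppose instead that $\Phi(S)<MN^{d-1}$. Since $\alpha\ge2/3$, \eqref{eqn: concavity} shows that at most
\[
s'=\min\{s,\lceil MN^{d-4/3}\rceil\}
\]
of the clusters meeting $S$ have $N^{1/2}$ vertices or more. The others have at most $j=\lfloor sN^{1/2}\rfloor\le n/4$ vertices in total. So if $|\C(S)|\ge k$, then $F(s',k-j)$ occurs. By Lemma~\ref{lem: join} and \eqref{eqn: fine}, this event has probability at most
\[
n^{Cs'}q(k-j)\le n^{Cs'}\exp(Chs N^{-1/2})\,q(k)\le n^{Cs'}e^{s}q(k).
\]
It remains to note that $s'\log n\le C\psi(s)$. Indeed, $\psi(s)\ge\frac13s\log N$ for $s\le N^{d-4/3}$, and $\psi$ is increasing.
\end{proof}

\subsection{Proof of the diameter bound}\label{ssec: shells}
Let $\varphi$ be the norm with unit ball $W$, and let $\lambda=\max_i\varphi(e_i)$. Given $x\in\Z^d$, define for integers $r\ge1$
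\[
V_r=\{y\in\Z^d:\varphi(y-x)\le\lambda r\},\qquad L_r=V_r\setminus V_{r-1}.
\]
Every edge leaving $V_r$ joins $L_r$ to $L_{r+1}$. Comparing volumes shows that $|L_r|\le CN^{d-1}$ for $r\le3N/\lambda$. In this range, and for $1\le s\le N^{d-1}$,
\begin{equation}\label{eqn: entropy}
L_r\cup L_{r+1}\text{ has at most $e^{C\psi(s)}$ subsets of size $s$.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm: diameter}]
Let $\eta=\eta(d,p)>0$ be a small constant, to be fixed at the end. Put $r_0=\lceil N/\lambda\rceil$ and $T=\lfloor\e N/(3\lambda)\rfloor$. Choose $\delta\le1/4$ so that \eqref{eqn: cheap} holds and Lemma~\ref{lem: ode} applies with this $T$.

\smallskip
{\it Step 1: Choice of the cut.}
Suppose that $A_n$ and the event in the statement occur. For large $n$, the set $V_{r_0+T}$ lies in $x+(1+\e/2)NW$. So the numbers $|\C\setminus V_r|$, for $r_0\le r\le r_0+T$, lie between $1$ and $\delta n$. By Lemma~\ref{lem: ode}, there is $r\in(r_0,r_0+T)$ such that
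\[
S_-=\C\cap L_r,\qquad S_+=\C\cap L_{r+1},\qquad s=|S_-|+|S_+|,\qquad m=|\C\setminus V_r|
\]
satisfy
\begin{equation}\label{eqn: cut}
s\le N^{d-1},\qquad m\le\delta n,\qquad\psi(s)\le\eta m^\alpha.
\end{equation}
The cluster $\C$ meets both $V_r$ and its complement. Hence $S_-$ and $S_+$ are nonempty, and the following two events occur.
\begin{enumerate}
\item[$E_-$:] The union of the $V_r$-clusters meeting $S_-$ intersects $L_r$ exactly in $S_-$, and has at least $n-m$ vertices.
\item[$E_+$:] The union of the $(\Z^d\setminus V_r)$-clusters meeting $S_+$ intersects $L_{r+1}$ exactly in $S_+$, and has $m$ vertices. One of these clusters has diameter at least $c\e N$.
\end{enumerate}

\smallskip
{\it Step 2: The probability of a given cut.}
Fix $r$, $m$ and $S_\pm$ satisfying \eqref{eqn: cut}. The events $E_-$ and $E_+$ are independent of each other and of the edges between $L_r$ and $L_{r+1}$. At most $2ds$ of those edges have an endpoint in $S_\pm$. If they are closed, then the union described in $E_\pm$ is $\C(S_\pm)$. By Lemma~\ref{lem: inner} and \eqref{eqn: cheap},
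\[
\PP(E_-)\le e^{Cs}\,\PP\big(n-m\le|\C(S_-)|<\infty\big)\le\exp\big(C\psi(s)+\eta m^\alpha\big)\,q(n).
\]
Since $t\mapsto t^\alpha$ is subadditive, Lemma~\ref{lem: perimeter} gives
\[
\PP(E_+)\le e^{Cs}\,\PP\big(|\C(S_+)|<\infty,\ \Phi(S_+)\ge m^\alpha+c\e N\big)\le\exp\big(Cs-cm^\alpha-c\e N\big).
\]

\smallskip
{\it Step 3: Summation.}
We multiply these bounds and sum over $S_\pm$, using \eqref{eqn: entropy} and \eqref{eqn: cut}. For given $r$, $m$ and $s$, the result is at most
\[
\exp\big((C\eta-c)m^\alpha-c\e N\big)\,q(n),
\]
where $c$ and $C$ depend only on $d$ and $p$. Fix $\eta$ so that $C\eta\le c$. There are at most $n^3$ triples $(r,m,s)$. Dividing by $q(n)$ and halving $c$ proves the theorem for large $n$.
\end{proof}

\section{Uniform convergence to the Wulff crystal}\label{sec: uniform}
It remains to exclude filaments of the infinite cluster inside the crystal, and to supply the hypotheses on volume from Theorem~\ref{thm: cerf}.

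\subsection{Inward filaments}
Removing an inward filament can only enlarge $\C$, so no volume has to be restored in this case.

\begin{proposition}\label{prop: inward}
For every $\e\in(0,1)$ there is $\delta>0$ such that for all large $n$ and all $x\in\Z^d$,
\[
\PP_n\Big(|\C_\infty\cap(x+NW)|\le\delta n\ \text{ and }\ \C_\infty\cap\big(x+(1-\e)NW\big)\ne\emptyset\Big)\le e^{-c\e N}.
\]
The constant $c$ does not depend on $\e$.
\end{proposition}
\begin{proof}
We use the shells of Section~\ref{ssec: shells}, with $r_0=\lfloor N/\lambda\rfloor$ and $T=\lfloor\e N/(3\lambda)\rfloor$. For large $n$, the set $V_{r_0-T}$ contains the lattice points of $x+(1-\e/2)NW$. Fix a small $\eta=\eta(d,p)$ and take $\delta$ from Lemma~\ref{lem: ode}. On the event in the statement, we apply that lemma to the sequence $|\C_\infty\cap V_{r_0-j}|$, $0\le j\le T$. We obtain $r\in(r_0-T,r_0)$ such that
\[
I=\C_\infty\cap V_r,\qquad S=I\cap L_r,\qquad s=|S|,\qquad m=|I|
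\]
satisfy $1\le s\le N^{d-1}$ and $\psi(s)\le\eta m^\alpha$. If $A_n$ also occurs, then so do the following events.
\begin{enumerate}
\item[$E_1(I)$:] The union of the $V_r$-clusters meeting $S$ is $I$, and one of them has diameter at least $c\e N$.
\item[$E_2(I)$:] In the graph induced on $\Z^d\setminus I$, the cluster of the origin is finite and has at least $n$ vertices, and no vertex of $V_r\setminus I$ lies in an infinite cluster.
\end{enumerate}
For a fixed set $I$ these events are independent. The first depends only on edges with an endpoint in $I$, and the second only on the other edges.

We claim that $A_n$ occurs if $E_2(I)$ occurs and all edges from $S$ to $L_{r+1}$ are closed. Clearly $|\C|\ge n$. An infinite self-avoiding open path from the origin would have to meet $I$, so it would have a last vertex $y$ in $V_r$. Then $y\in L_r\setminus S$, so $y\notin I$. The part of the path from $y$ on avoids $I$, which contradicts $E_2(I)$. This proves the claim, and it gives
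\[
\PP(E_2(I))\le e^{Cs}q(n).
\]

Now fix $r$, $m$ and $S$, and sum over the sets $I\subset V_r$ with $|I|=m$ and $I\cap L_r=S$. The events $E_1(I)$ are disjoint. If one of them occurs and the edges from $S$ to $L_{r+1}$ are closed, then $\C(S)=I$. By Lemma~\ref{lem: perimeter},
\[
\sum_I\PP(E_1(I))\le\exp\big(Cs-cm^\alpha-c\e N\big).
\]
Summing over $S$ by \eqref{eqn: entropy}, and then over $r$, $m$ and $s$, we conclude as in Step~3 of the proof of Theorem~\ref{thm: diameter}.
\end{proof}

\subsection{Conclusion of the proof}\label{ssec: conclusion}
\begin{proof}[Proof of Theorem~\ref{thm: main}]
{\it Step 1: The upper bound.}
Theorem~\ref{thm: cerf} extends to all large $n$. Indeed, let $n'=\lfloor N\rfloor^d$. Then $A_n\subset A_{n'}$, and Theorem~\ref{thm: volume} gives $q(n')\le\exp(ChN^{d-2})q(n)$. This factor is negligible at surface order, and replacing $\lfloor N\rfloor$ by $N$ in \eqref{eqn: weak} only requires us to increase $\gamma$ by a constant factor.

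Fix $\e$, and let $\delta\in(0,1)$ be admissible in both Theorem~\ref{thm: diameter} and Proposition~\ref{prop: inward}. Test \eqref{eqn: weak} with constants, with Lipschitz approximations of $1_W$ from inside, and with bump functions. If $\gamma$ is small in terms of $\e$ and $\delta$, we find that with $\PP_n$-probability at least $1-\exp(-c_\gamma N^{d-1})$ there is $x\in\Z^d$ such that
\begin{equation}\label{eqn: measure}
|\C|\le\Big(1+\frac\delta2\Big)n,\qquad|\C\cap(x+NW)|\ge\Big(1-\frac\delta2\Big)n,\qquad\sup_{y\in x+NW}\dist(y,\C)\le\e N.
\end{equation}
In particular $|\C\setminus(x+NW)|\le\delta n$, and $x\in[-3n,3n]^d$.

Choose $L$ so that $\PP(\diam\C\ge L)\le(1+\delta/4)\theta$. Whether the cluster of a vertex has diameter at least $L$ depends only on the edges within distance $L$ of it. The set $x+NW$ contains $(1+o(1))n/\theta$ vertices. We split them into residue classes modulo $2L+1$ and apply Hoeffding's inequality. Outside an event of probability $e^{-c_\delta n}$, for every $x\in[-3n,3n]^d$ at most $(1+\delta/2)n$ of these vertices lie in clusters of diameter at least $L$. By \eqref{eqn: lower}, the exceptional event has $\PP_n$-probability at most $e^{-c_\delta n/2}$. Outside it, \eqref{eqn: measure} implies
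\[
|\C_\infty\cap(x+NW)|\le\delta n.
\]
Theorem~\ref{thm: diameter}, Proposition~\ref{prop: inward} and a union bound over $x$ now give
\[
\PP_n(G_\e^c)\le\exp(-c_\gamma N^{d-1})+e^{-c_\delta n/2}+2(6n+1)^de^{-c\e N}\le e^{-c\e N/2}
\]
for all large $n$.

\smallskip
{\it Step 2: The lower bound.}
Let $w$ be the width of $W$ in the direction $e_1$, and let $t=\lceil(w+3)\e N\rceil$. On $A_n\cap G_\e$, the width of $\C$ in that direction is at least $(w-2\e)N$. Let $y$ be the lexicographically largest vertex of $\C$. Open the straight path from $y$ to $y+te_1$, and close all other edges at $y+e_1,\dots,y+te_1$. The new cluster of the origin is the union of $\C$ and this path. Its width exceeds $(1+\e)wN$, so the new configuration lies in $A_n\cap G_\e^c$.

The vertex $y$ can be recovered from the new configuration, and at most $2dt$ edges at known positions were changed. Therefore $\PP_n(G_\e^c)\ge e^{-Ct}\,\PP_n(G_\e)$. Since $\PP_n(G_\e)\ge1/2$ by Step~1, this is at least $e^{-C\e N}$ for large $n$, after increasing $C$.
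\end{proof}

\end{document}
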